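# On the Blow-up for the Boltzmann Equation of a Gas of Hard Cubes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Boltzmann equation for a three dimensional gas of elastic cubes which translate without rotating. For every $\beta<1$ we construct a nonnegative, compactly supported initial datum of class $C^\beta$ whose solution blows up in finite time. The speeds remain bounded, while the mass density becomes infinite at a single point. The singularity is produced by an infinite sequence of interactions between thin packets of particles.

## 1 - Introduction

Consider a dilute gas of identical hard cubes, whose edges stay parallel to the coordinate axes (see for example [8]). When two cubes collide along faces perpendicular to the $i$-th axis, they exchange the $i$-th components of their velocities $v,v^*$. Call $v^{(i)},v^{*(i)}$ the resulting velocities. In suitable units, the Boltzmann equation of this gas is

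$$\partial_t f+v\cdot\nabla_x f=\sum_{i=1}^3\int_{\mathbb R^3}|v_i-v_i^*|\,\Big[f(v^{(i)})f(v^{*(i)})-f(v)f(v^*)\Big]\,dv^*,\qquad x,v\in\mathbb R^3.\tag{1.1}$$

It differs from the equation for hard spheres only in the distribution of the normal vector at impact. Mass, momentum and energy are conserved, and the $H$-theorem holds. In the plane, for gases with the four velocities $(\pm1,\pm1)$, it formally reduces to the Broadwell model.

Take a continuous, nonnegative, compactly supported initial datum

$$f(0,x,v)=\bar f(x,v).\tag{1.2}$$

Collisions leave every cube $[-L,L]^3$ of velocities invariant. Integrating along characteristics and using the contraction principle, one finds on a short time interval a unique bounded solution with velocities in such a cube. It is continuous and nonnegative, and can be prolonged as long as it stays bounded.

The basic question, here as for other Boltzmann equations, is whether this local solution can become singular. For the classical kernels there are global solutions near vacuum [10] and renormalized solutions for large data [6]. Blow-up is known when the loss term is removed [1]. It has recently been proved for the full equation with very hard potentials, that is, with kernels of size $|v-v^*|^\gamma$, $\sqrt3<\gamma\le2$. See [4, 11], which follow the work [2] on the Landau equation. These singularities are lifted from implosions of the Euler equations. For hard particles one has $\gamma=1$, and the smooth isentropic implosions used in those papers cannot be lifted [7].

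For discrete velocity models, Illner [9] found solutions which grow without bound as $t\to\infty$. Bressan and Fonte [3] excluded self-similar blow-up for the planar Broadwell model. They also outlined a possible mechanism for blow-up, in which narrow packets of increasing density keep deflecting one another.

In the present paper we prove that a mechanism of this kind does produce a singularity for (1.1). For every $\beta<1$ there is a datum $\bar f\in C^\beta$ for which the density $\rho=\int f\,dv$ satisfies

$$\frac{1}{C(T-t)^p}\le\|\rho(t)\|_{L^\infty}\le\frac{C}{(T-t)^p},\qquad\quad \rho(t,x)\le\frac C{|x|},\qquad\quad 0\le t<T,\tag{1.3}$$

with $T<\infty$ and $p>1$. We know of no published example of blow-up for elastic hard particles in three dimensions. Unlike those in [4, 11], our data are only Hölder continuous.

The idea is as follows. A thin sheet of particles, of unit extension, runs edge first into a second sheet, the *mirror*, of density $D$ and thickness $\lambda^2$. Some of the collision products remain inside both sheets. They form a much smaller packet, whose density is $D$ times that of the first sheet. If $D\lambda^2\ll1$, the two sheets are barely depleted. We repeat this interaction on scales which shrink by the factor $\lambda$, each sheet eventually serving as a mirror for thinner ones. The process sustains itself if

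$$\lambda^{-1}\ll D\ll\lambda^{-2}.\tag{1.4}$$

The general plan of building a singularity from Hölder data with infinitely many separated scales is familiar from the Euler equations [5].

The main difficulty is that each new particle suffers about $D$ further collisions before leaving the mirror. We show that their gain and loss terms almost cancel. This depends on the fact that all products $f_1(v_1)f_2(v_2)f_3(v_3)$ are equilibria of (1.1).

Section 2 describes the geometry. The effect of one interaction is stated in Section 3 and proved in Section 4. The singular solution is constructed in Section 5, and the last section discusses the scope of the method.

## 2 - Labels and generations

It is convenient to place the singularity at $t=0$, $x=0$. Fix $\mu\doteq10^{-4}$, and let $\lambda,\nu,\eta\in\,]0,1[$ be small parameters. For integers $g\ge0$, $n\ge2$, define

$$\sigma_g\doteq\mu^g,\qquad \ell_g\doteq\lambda^g,\qquad \eta_g\doteq\eta\nu^g,\qquad T_n\doteq\frac{100\,\ell_{n-2}}{\sigma_n},\qquad t_n\doteq-2T_n .$$

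The initial time is $t_2$. The interval $[t_n,t_{n+1}]$ is called **stage** $n$.

A **label** of **generation** $g$ is an element $a=(g,s,\omega)$, with $s\in[-2,152]$ and $\omega\in[-1,1]$. It stands for the one-dimensional free motion

$$X_a(t)\doteq\sigma_gT_{g+2}-s\ell_g+V_a\,t,\qquad\quad V_a\doteq\sigma_g(1+\eta_g\omega).\tag{2.1}$$

Distinct labels give distinct motions. A **triple** of labels $(a_1,a_2,a_3)$ thus determines a characteristic of (1.1). Its **type** is the list of its three generations.

Fix a smooth function $\varphi_0$ with values in $[0,1]$, with support $[-1,1]$, and equal to $1$ on $[-\frac12,\frac12]$. Fix also a smooth $\psi\ge0$, supported in $[-1,1]$, with $\int\psi=1$. Assign the numbers $0,10,\dots,50$ bijectively to the six ordered pairs $i\ne j$, and call them $\tau_{ij}$. Define

$$\varphi_i(s)\doteq\sum_{j\ne i}\Big[\varphi_0(s-\tau_{ij})+\varphi_0(s-\tau_{ji}-100)\Big],\qquad \chi_i(a)\doteq\frac{\varphi_i(s)\,\psi(\omega)}{\sigma_g\eta_g},\qquad \chi\doteq\prod_{i=1}^3\chi_i(a_i).$$

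We regard $\chi$ as a function of $(t,x,v)$, equal to zero on all other characteristics. A collision exchanges two labels in the same direction. Hence $f=\chi w$ solves (1.1) if

$$\partial_tw+v\cdot\nabla_xw=\sum_{i=1}^3\int|v_i-v_i^*|\,\Big[w(v^{(i)})w(v^{*(i)})-w(v)w(v^*)\Big]\,\chi(v^*)\,dv^*.\tag{2.2}$$

During stage $n$, a label in direction $i$ is **admissible** if either $g\ge n-1$ or $s\in\operatorname{supp}\varphi_i$. The equation (2.2) is closed on triples of admissible labels, and we consider no others. The triple with velocity $v^*$ in (2.2) will be called the **partner**.

In stage $n$ we use **rescaled variables**, with $\ell_{n-2}$ as unit of length, $\sigma_{n-2}$ as unit of speed, and time

$$\tau\doteq\frac{\sigma_{n-2}}{\ell_{n-2}}\,(t+T_n),\qquad\quad|\tau|\le100\mu^{-2}.\tag{2.3}$$

In these variables $\ell_{n-2}w$ solves (2.2), with the same measure $\chi(v^*)dv^*$.

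The symbols $\mathcal O(\cdot)$ and $\lesssim$ always refer to *absolute* constants, depending only on $\mu,\varphi_0,\psi$. In particular, each stage has rescaled duration $\mathcal O(1)$. We assume throughout that $\lambda$ and then $\eta$ are sufficiently small.

**Lemma 1.** *During stage $n$ the following hold.*

*(i) Labels of generation $g\ge n-1$ satisfy $1.1\,\sigma_gt\le X_a(t)\le0.4\,\sigma_gt$.*

*(ii) If two labels of different generations have the same position, one has generation $n-2$ and the other has generation at least $n-1$.*

*(iii) The types of two triples at the same point differ in at most two directions. If they differ in two, these directions can be named $i,j$ so that $|\tau-\tau_{ij}|<2$, the generations in direction $i$ are $n-2$ and some $h>n$, and those in direction $j$ are $n-2$ and $n$.*

**Proof.** Set $\xi_g\doteq\sigma_gT_{g+2}=100\mu^{-2}\ell_g$. If $g\ge n-1$, then $\xi_g\le\sigma_g|t|/2$, which gives (i). If $g\le n-3$, then $\sigma_g|t|\lesssim\lambda\xi_g$, so $X_a\ge0.9\,\xi_g$. Since $X_a\le1.1\,\xi_g$ for every $g$, (ii) follows.

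The rescaled position of a label is

$$\tau-s+\mathcal O(\eta)\quad\text{if }g=n-2,\qquad\qquad\mu^{g-n}(\mu^2\tau-100)+\mathcal O(\lambda+\eta)\quad\text{if }g\ge n-1.\tag{2.4}$$

An admissible label of generation $n-2$ in direction $i$ has $|s-c|\le1$, where $c$ is the center of one of the four bumps of $\varphi_i$. It can meet generation $h$ only when $\tau$ has distance less than $2$ from

$$c\quad(h>n),\qquad\qquad c-100\quad(h=n),\qquad\qquad\frac{c-10^6}{1-\mu}\quad(h=n-1).$$

The twelve centers are distinct multiples of $10$ in $[0,150]$. Two such time windows, belonging to different directions, can therefore overlap only if their midpoints are $c$ and $c'-100=c$. Then $c=\tau_{ij}$ is a center for $\varphi_i$, and $c'=\tau_{ij}+100$ is a center for $\varphi_j$. This proves (iii). $\square$

By (ii), at most two generations meet in each direction. Hence

$$\int\chi(t,x,v^*)\,dv^*\le8.\tag{2.5}$$

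Thus (2.2) has a unique local solution for bounded data, which preserves nonnegativity and can be prolonged while bounded. Notice that a collision preserves the pair of types, unless these differ in two directions.

**Lemma 2.** *Assume that $w(t_2)$ vanishes except on permutations of the types $(0,1,g)$, $g\ge2$. Then during stage $n$, among the types with all entries $\ge n-2$, the solution vanishes except on permutations of*

$$(h,n-2,n-1),\ \ h\ge n,\qquad\quad(n-2,n-2,n-1),\qquad\quad(h,n,n-1),\ \ h>n.\tag{2.6}$$

**Proof.** By Lemma 1(ii), the types with entries $\ge n-2$ satisfy a closed system. Suppose that two triples with types in (2.6) collide and change their types. By Lemma 1(iii) the generation which they share is $n-1$, and the new types again belong to (2.6).

Consequently, in the equation for a type outside (2.6), every term contains a factor whose type is outside (2.6). By Gronwall's lemma these types vanish throughout the stage, if they do at time $t_n$. The only types in (2.6) with all entries $\ge n-1$ are those of the last family, and they form the first family for stage $n+1$. The conclusion follows by induction. $\square$

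## 3 - The interaction of sheets

Fix $0<\alpha<1$ and set

$$D\doteq\lambda^{-1-\alpha},\qquad\varepsilon\doteq\sqrt{D\lambda^2}=\lambda^{(1-\alpha)/2},\qquad\delta\doteq\varepsilon^{1/6},\qquad\theta_g\doteq\eta_g^{\alpha/2}.$$

Let $g\ge n$, and let $(i,j,l)$ be a permutation of $(1,2,3)$. A **sheet** at stage $n$, of generation $g$ and **orientation** $(i,j,l)$, is a datum at time $t_n$ on the triples which have generations $g$, $n-2$, $n-1$ in the directions $i,j,l$. These three labels are called respectively **own**, **old** and **new**. We write the sheet as

$$\ell_{n-2}\,w(t_n)=D\,\lambda^{\alpha(g-n)}A\,W,\tag{3.1}$$

where the number $A\ge0$ is its **amplitude** and the function $W$ is its **profile**. Profiles are continuous, and smooth in the variables $s$ with bounded derivatives. The sheets with $g=n$ are the mirrors.

The proof in Section 4 produces an absolute constant $K_0\ge1$ and a constant $C_0\ge D^2$ depending only on $\alpha,\lambda$. The parameters are chosen in the following order.

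1. Set $\kappa\doteq1/(4K_0)$ and $\nu\doteq\kappa^2$. Then take $\lambda$ small.

2. Choose $N\ge1$ such that
$$C_0\lambda^{\alpha k/2}\le\varepsilon\kappa^k\qquad\text{for all }k\ge N.\tag{3.2}$$
Put $\Lambda_k\doteq\kappa^k$ for $k\ge N-1$, and $\Lambda_{k-1}\doteq C_0(\Lambda_k+\lambda^{-k})$ for $k=N-1,\dots,0$.

3. Choose an integer $r\ge3$ such that
$$(2C_0)^{1/(r-1)}\le\nu^{-\alpha/2}.\tag{3.3}$$
Then take $M$ large and set $M_n\doteq M(2C_0)^n$.

4. Finally, take $\eta$ small.

We write $\partial_{\rm own},\partial_{\rm old},\partial_{\rm new}$ for derivatives with respect to the $s$-components of the labels. We write $\operatorname{osc}_{\rm own},\operatorname{osc}_{\rm new}$ for the largest variation obtained by changing only the corresponding $\omega$-component. With $m\doteq g-n$, a profile is **regular** if

- **(R1)** $\ W\ge0$ and $|W-\varphi_j(s_{\rm old})|\le\delta$,
- **(R2)** $\ |\partial_{\rm own}W|\le\delta^3\kappa^m$, $\ |\partial_{\rm new}W|\le\delta^2$, $\ |\partial_{\rm old}W|\le\delta^{-1}$,
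- **(R3)** $\ \operatorname{osc}_{\rm own}W\le\Lambda_m\theta_g$, $\ \operatorname{osc}_{\rm new}W\le\Lambda_{-1}\theta_{n-1}$,
- **(R4)** $\ |\partial^r_{\rm own}W|,\ |\partial^r_{\rm old}W|,\ |\partial^r_{\rm new}W|\le M_n$.

We now isolate the part of the solution which can influence one sheet. Take the orientation $(1,2,3)$ and $g>n$. Let $\Omega$ consist of the times in stage $n$ and the triples for which $a_3$ has generation $n-1$ and

$$X_{a_1}(t)<\frac{\sigma_gt}4,\qquad\qquad X_{a_2}(t)<\frac{\sigma_nt}4.\tag{3.4}$$

By Lemma 1, $a_1$ has generation at most $g$, and $a_2$ at most $n$. Both move faster than the respective boundaries in (3.4), so backward characteristics remain in $\Omega$. As in Lemma 2, we set $w=0$ on the types outside (2.6). Listing only the first two generations, the remaining types in $\Omega$ are

$$P_h=(h,n-2),\ \ n\le h\le g,\qquad B=(n-2,n),\qquad R_h=(h,n),\ \ n<h\le g,\qquad J=(n-2,n-2).$$

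A partner whose third generation is not $n-1$ has the same first two generations as the given triple, by Lemma 1(iii). Its type is outside (2.6), and both its gain and its loss terms vanish. Hence (2.2) is a closed system on $\Omega$. The only collisions which change types are

$$P_h+B\ \longleftrightarrow\ R_h+J,\qquad h>n,$$

and these occur for $|\tau-\tau_{12}|<2$.

**Lemma 3.** *At time $t_n$, let $P_n,\dots,P_g$ be sheets with regular profiles $W_h$ and amplitudes $A_h\in[0,1]$. Let $B$ be a mirror of orientation $(2,1,3)$, with a regular profile and amplitude $1$. Let $R_h$ and $J$ vanish.*

*Then the solution exists on all of $\Omega$. At time $t_{n+1}$, its restriction to $R_g$ is a sheet at stage $n+1$, of orientation $(1,3,2)$, with a regular profile and amplitude $\gamma A_g$, where $1\le\gamma\le5$. Both $\gamma$ and the new profile depend continuously on $(A_g,W_g)$ in the sup norm. The same holds after any permutation of the three directions.*

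## 4 - Estimates for a single stage

**Proof of Lemma 3.** We use the rescaled variables and write $m=g-n\ge1$, $k=h-n$. We first study a reduced system, in which the frequent collisions are omitted. We then show that these collisions have a negligible effect.

STEP 1: Normalization. Set $d_h\doteq D\lambda^{\alpha k}A_h$ and define $U$ by

$$\ell_{n-2}w=d_hU\ \text{ on }P_h,\qquad DU\ \text{ on }B,\qquad Dd_hU\ \text{ on }R_h,\qquad\varepsilon U\ \text{ on }J.\tag{4.1}$$

Then $U$ satisfies (2.2), with a constant coefficient in front of each term. These coefficients are polynomial in the $d_h$, so the system also makes sense when $A_h=0$.

The gain of $R_h$ from $P_h$ and $B$ has coefficient $1$. We call it the **main term**. The **weight** of any other term is its coefficient times the supremum, over characteristics, of $\iint|v_i-v_i^*|\chi(v^*)\,dv^*d\tau$, the integral being restricted to the relevant type of partner.

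A label of generation $n-2$ crosses the labels of generation $n+k$ having a given velocity in a time $\mathcal O(\lambda^{k+2})$. Two triples of the same type have relative speed $\mathcal O(\eta)$. This yields the following bounds, up to absolute constants.

| triple | partner | coefficient | weight |
|---|---|---|---|
| any (main term excluded) | $J$ | $\varepsilon$ | $\varepsilon$ |
| $P_h$ or $J$ | $B$ | $D$ | $\varepsilon^2$ |
| $B$ or $J$ | $P_h$ | $d_h$ | $\varepsilon^2\lambda^k$ |
| $B$ or $J$ | $R_h$ | $Dd_h/\varepsilon$ | $\varepsilon\lambda^{k-1}$ |
| $P_h$, $R_h$, or $B$ (with $k=0$) | same type | $D^2\lambda^{\alpha k}$ | $D^2\lambda^{\alpha k}\eta$ |
| $P_h$ or $R_h$, with $k\ge N$ | the other of the two | $D^2\lambda^{\alpha k}$ | $D^2\lambda^{\alpha k}$ |

We call these terms **weak**. The same bounds hold if one factor $\varphi_i$ in $\chi$ is replaced by $|\varphi_i'|$. By (3.2) and the smallness of $\eta$, their total weight is $\mathcal O(\varepsilon)$. More precisely, those whose partner has first generation $n+k$, $k\ge1$, have total weight

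$$\mathcal O\big(\varepsilon\lambda^{\alpha(k-1)/2}\big).\tag{4.2}$$

The remaining terms are called **stiff**. They are the collisions of $R_h$ with the partner $B$, and the collisions between $P_h$ and $R_h$ with $k<N$. All of them preserve types.

STEP 2: The reduced system. Let $\bar U$ solve the system without stiff terms, with the same initial data. The main term enters only the equations for $R_h$, and involves only $P_h$ and $B$. A continuity argument therefore shows that $\bar U$ exists on $\Omega$, with

$$|\bar U-U(t_n)|\lesssim\varepsilon\quad\text{on }P_h,B,J,\qquad\qquad|\bar U|\lesssim1\quad\text{on }R_h.\tag{4.3}$$

Here values are compared along characteristics.

Consider the derivatives

$$\partial_1\doteq\lambda^{m+2}\partial_{x_1},\qquad\partial_2\doteq\lambda^2\partial_{x_2},\qquad\partial_3\doteq\lambda\,\partial_{x_3}.$$

They commute with the transport operator. On $R_g$ they coincide, up to sign, with $\partial_{\rm own},\partial_{\rm new},\partial_{\rm old}$ for stage $n+1$.

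The function $\partial_i\bar U$ solves a linear system with the same triangular structure and the same weights. It has source terms, in which the derivative falls on $\chi$. Thus, for an absolute constant $K_0$,

$$\sup|\partial_i\bar U|\le K_0\Big(\sup|\partial_iU(t_n)|+E_i\Big),$$

where $E_i$ bounds the integral of the absolute value of the sources along characteristics.

By (R2), for $i=1,2,3$ the initial derivatives are bounded by $\delta^3\kappa^m$, $\delta^3$ and $1$ respectively. Moreover $E_3\lesssim1$ and $E_2\lesssim\lambda^2+\varepsilon$. On a label of generation $n+k$, the derivative $\partial_1$ produces a factor $\lambda^{m-k}$. By (4.2),

$$E_1\lesssim\lambda^{m+2}+\varepsilon\lambda^m+\varepsilon\sum_{k=1}^m\lambda^{m-k}\lambda^{\alpha(k-1)/2}\lesssim\varepsilon\kappa^{m-1}.$$

For small $\lambda$ we thus have $E_1\le\delta^3\kappa^m$, and therefore

$$|\partial_1\bar U|\le\tfrac12\delta^3\kappa^{m-1},\qquad|\partial_2\bar U|\le\tfrac12\delta^2,\qquad|\partial_3\bar U|\le\tfrac12\delta^{-1}.\tag{4.4}$$

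We now compute $\bar U(t_{n+1})$ on $R_g$. By (4.3), up to $\mathcal O(\varepsilon)$ it is the integral of the main term evaluated on the initial profiles. In the profiles of $P_g$ and $B$, freeze the own and new labels at $s=\omega=0$. This gives functions $F$ and $G$ of the old label alone. By (R2) and (R3), they differ from the profiles by $\mathcal O(\delta^2)$. The integration over $v_3^*$ gives the factor $\varphi_3(s_3)+\mathcal O(\eta/\lambda)$. Hence

$$\bar U(t_{n+1})=\Gamma(a_1,a_2)\,\varphi_3(s_3)+\mathcal O(\delta^2),$$

where

$$\Gamma\doteq\iiint\big(|v_1-v_1^*|+|v_2-v_2^*|\big)\,G(a_1^*)F(a_2^*)\,\varphi_1(s_1^*)\varphi_2(s_2^*)\,\psi(\omega_1^*)\psi(\omega_2^*)\,d\omega_1^*d\omega_2^*d\tau .$$

Here $a_i^*$ is the label of generation $n-2$, with component $\omega_i^*$, having the same position as $a_i$ at time $\tau$.

As $a_1,a_2$ vary, their positions change by $\mathcal O(\lambda^2+\eta)$ and their speeds by $\mathcal O(\eta)$. By (R2), $\Gamma$ changes by $\mathcal O(\delta^2)$. Let $\gamma$ be its value when $s=\omega=0$ in both labels.

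By (2.4), on the support of the integrand both $s_1^*-\tau_{12}$ and $s_2^*-\tau_{12}-100$ differ from $\tau-\tau_{12}$ by less than $0.03$. Each relative speed differs from $1$ by less than $\mu$. Together with (R1) and the choice of $\varphi_0$, this gives $1\le\gamma\le5$. We conclude that

$$\bar U(t_{n+1})=\gamma\,\varphi_3(s_3)+\mathcal O(\delta^2)\qquad\text{on }R_g.\tag{4.5}$$

STEP 3: Rough estimates. Let $U\ge0$ solve the full system, on an initial part of the stage where $\sup|U-\bar U|\le1$. Then $U\lesssim1$. The sum of all coefficients in each equation is $\mathcal O(D^2/\varepsilon)$. Gronwall's lemma gives

$$|\partial_iU|\le C_0,\tag{4.6}$$

with a constant depending only on $\alpha,\lambda$. The same argument applies on the smaller region obtained by replacing $g$ with $h$ in (3.4). Hence

$$|\partial_{x_1}U|\le C_0\lambda^{-k-2}\qquad\text{on }P_h,R_h.\tag{4.7}$$

Next, let $C_r$ denote constants depending on $\alpha,\lambda,r$. By (R2), (R4) and the Landau-Kolmogorov interpolation inequality on intervals of length at least $2$, the initial data satisfy

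$$|\partial_i^qU|\le C_r\,M_n^{(q-1)/(r-1)},\qquad1\le q\le r.\tag{4.8}$$

This bound persists, by induction on $q$. Indeed, for $q\ge2$ the function $\partial_i^qU$ solves a linear system whose homogeneous part does not depend on $q$. Its sources contain products $\partial_i^{q'}U\cdot\partial_i^{q''}U$ with $q',q''<q$ and $q'+q''\le q$. These are bounded by $C_rM_n^{(q-2)/(r-1)}$. For $q=r$ and $M$ large we obtain

$$|\partial_i^rU|\le C_0M_n+C_rM_n^{(r-2)/(r-1)}\le M_{n+1}.\tag{4.9}$$

It is essential that $C_0$ is independent of $r$. The same proof gives (4.8) for $\bar U$.

To estimate oscillations, fix a label $a$ in direction $i$, of generation $h=n+k$ with $k\ge-1$. Consider the equations for the triples containing $a$. In each term, exactly one of the two factors $U$ carries this label. Treating the other factor as a coefficient, we obtain a linear system

$$\frac{d}{d\tau}U_a=\mathcal L_aU_a,\tag{4.10}$$

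where $U_a$ is a function of time and of the two remaining labels. Its domain does not depend on the choice of $a$ within its generation.

The operator $\mathcal L_a$ depends on $a$ only through its position and velocity. Changing the $\omega$-component of $a$ changes these by $\mathcal O(\eta_h)$. By (4.6) and (4.7), it changes $\mathcal L_a$ in operator norm by at most $C\lambda^{-k}\eta_h$, with $C=C(\alpha,\lambda)$. Using (R3) and Gronwall's lemma, and enlarging $C_0$, we find that the corresponding oscillation satisfies

$$\operatorname{osc}U\le C_0(\Lambda_k+\lambda^{-k})\,\theta_h.\tag{4.11}$$

For $0\le k<N$, the right hand side equals $\Lambda_{k-1}\theta_h$.

STEP 4: Cancellation in the stiff terms. Let $C_1$ denote constants depending on $\alpha,\lambda,N$.

In a stiff collision, the two triples have equal generations in two directions, and these generations lie between $n-1$ and $n+N-1$. Each outgoing triple is obtained from the incoming triple of the same type by exchanging labels in these two directions only.

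Two labels of generation $h=n+k$ with the same position satisfy $|s-s^*|\lesssim\lambda^{-k-2}\eta_h$. By (4.6), (4.7) and (4.11), each exchange therefore changes $U$ by at most $C_1\theta_{n-1}$. Gain and loss have the same coefficient, so

$$|\text{sum of the stiff terms}|\le C_1\theta_{n-1}.\tag{4.12}$$

Thus $U$ solves the reduced system up to the error (4.12). By Gronwall's lemma,

$$|U-\bar U|\le C_1\theta_{n-1}.\tag{4.13}$$

For small $\eta$ this is less than $\frac12$. Hence $U$ exists on all of $\Omega$ and satisfies the above estimates there.

On $R_g$ we interpolate between (4.13) and the case $q=2$ of (4.8). By (3.3),

$$|\partial_i(U-\bar U)|\le C\Big(\theta_{n-1}M_n^{1/(r-1)}\Big)^{1/2}\le C'\eta^{\alpha/4}\le\tfrac12\delta^3\kappa^N.\tag{4.14}$$

Here $C,C'$ do not depend on $n,g,\eta$, and the last inequality holds for small $\eta$.

Define the new profile as $U(t_{n+1})/\gamma$ on $R_g$. Since $\lambda D=\lambda^{-\alpha}$, comparison of (3.1) and (4.1) shows that its amplitude is $\gamma A_g$. Recalling that $\gamma\ge1$, we have obtained:

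- (R1), from (4.5) and (4.13);
- (R4), from (4.9);
- the bounds on $\partial_{\rm new}$ and $\partial_{\rm old}$, from (4.4) and (4.14);
- the bound on $\operatorname{osc}_{\rm new}$, from (4.11) with $k=0$;
- when $m<N$, the bounds on $\partial_{\rm own}$ and $\operatorname{osc}_{\rm own}$, from (4.4), (4.14) and (4.11).

STEP 5: Dependence on the own label when $m\ge N$. Here we cannot afford a factor $C_0$ at every stage. Consider (4.10) for a label $a$ of generation $g$ in direction $1$. Its unknowns have types $P_g$ and $R_g$. We claim that solutions of $\frac d{d\tau}Z=\mathcal L_aZ+E$ satisfy

$$\sup|Z|\le K_0\big(\sup|Z(t_n)|+\sup|E|\big),\tag{4.15}$$

with an absolute constant.

The only stiff terms in this system are those of $R_g$ with the partner $B$. They can be written as

$$\sum_{i=1}^3\int c_i\,\big[Z(v')-Z(v)\big]\,dv^*+e\,Z(v),$$

where $v'$ is the outgoing triple of type $R_g$. We have $c_i\ge0$, because $U\ge0$. The function $e$ is an integral of differences between the outgoing and incoming values of $U$ on $B$. As in Step 4, $|e|\le C_1\theta_{n-1}\le\varepsilon$.

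By the maximum principle, the terms containing $c_i$ do not increase the sup norm. In the equation for $R_g$, all weak terms are pointwise $\mathcal O(\varepsilon)\sup|Z|$. The equation for $P_g$ contains only weak terms. Therefore

$$\sup_{P_g}|Z|\lesssim\sup|Z(t_n)|+\sup|E|+\varepsilon\sup|Z|,$$

$$\sup_{R_g}|Z|\lesssim\sup|Z(t_n)|+\sup|E|+\sup_{P_g}|Z|+\varepsilon\sup|Z|.$$

This proves (4.15).

In the rest of this step, $C$ depends only on $\alpha,\lambda$. We observe that

$$|\partial_{x_1}U|\le C\qquad\text{on }B,J.$$

Indeed, differentiate the equations for these two types. By (4.7), partners with first generation $n+k$ produce sources of size $C\lambda^{\alpha k}\lambda^{-k}$. For each partner velocity, these act during a time $\mathcal O(\lambda^{k+2})$. Their integrals are thus summable in $k$, and Gronwall's lemma applies.

The terms of $\mathcal L_a$ whose partner has type $B$ or $J$ are consequently Lipschitz in the position of $a$, with constant $C$. The other terms have size $C\lambda^{\alpha m}$ and Lipschitz constant $C\lambda^{\alpha m-m}$. If the positions and speeds of two labels $a,\tilde a$ differ by at most $\Delta$, then

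$$\|\mathcal L_a-\mathcal L_{\tilde a}\|\le C\Big(\Delta+\lambda^{\alpha m}\min\{1,\ \lambda^{-m}\Delta\}\Big).$$

We apply (4.15) to $Z=U_a-U_{\tilde a}$, choosing $C_0$ larger than the constants which arise. If only $s$ varies, then $\Delta=\lambda^{m+2}|s-\tilde s|$. By (3.2),

$$|\partial_{\rm own}U|\le K_0\delta^3\kappa^m+C_0\lambda^{\alpha m}\le\delta^3\kappa^{m-1}.$$

If only $\omega$ varies, then $\Delta\lesssim\eta_g$. We use $\min\{1,y\}\le y^{\alpha/2}$ and $\eta_g\le\eta^{1/2}\kappa^m\theta_g$ to get

$$\operatorname{osc}_{\rm own}U\le\Big(K_0\kappa^m+C_0\eta^{1/2}\kappa^m+C_0\lambda^{\alpha m/2}\Big)\theta_g\le\kappa^{m-1}\theta_g=\Lambda_{m-1}\theta_g.$$

Hence the new profile is regular in all cases. Continuous dependence on $(A_g,W_g)$ follows from Gronwall's lemma and the formula for $\gamma$. $\square$

## 5 - The blow-up solution

**Theorem 1.** *For every $0<\beta<1$ there exist a nonnegative, compactly supported function $\bar f\in C^\beta(\mathbb R^3\times\mathbb R^3)$ and constants $T,C>0$, $p>1$ with the following property. The solution of (1.1)-(1.2) is continuous for $0\le t<T$, is bounded for $0\le t\le T'$ whenever $T'<T$, and has velocities in a fixed compact set. Its density satisfies (1.3). In particular, it blows up at time $T$, and the density becomes unbounded only at $x=0$.*

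**Proof.** Fix $\alpha\in\,]\beta,1[$. Choose the parameters as in Section 3, requiring also that $\lambda^{\alpha-\beta}<\mu\nu$. We work on the interval $[t_2,0[$, so that $T=|t_2|$.

STEP 1: The initial data. At time $t_2$ we place one sheet for each generation $g\ge2$ and each orientation $(i,j,l)$, with the regular profile $W=\varphi_j(s_{\rm old})$. On all other triples $w(t_2)=0$.

We choose the amplitudes by induction on $g$. The requirement is that, under repeated application of Lemma 3, each sheet of generation $g$ has amplitude at most $1$ at the stages $n<g$, and exactly $1$ at stage $g$.

For $g=2$, take $A=1$. Let $g>2$ and fix an initial orientation. The relevant problems in Lemma 3 involve this sheet and sheets of lower generations only, and the latter are already determined. Start with $A\in[0,1]$ and apply the lemma for $n=2,\dots,g-1$, replacing the new amplitude by $1$ whenever it exceeds $1$.

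The final amplitude is a continuous function of $A$. It equals $0$ for $A=0$. Since $\gamma\ge1$, an amplitude which reaches $1$ stays there, so the final amplitude equals $1$ for $A=1$. Choose the smallest $A$ for which it equals $1$. For smaller values no truncation takes place, and by continuity none takes place for this value. This completes the induction.

Let $w$ be the maximal bounded solution of (2.2) with these data. By Lemma 2 and uniqueness, on each region $\Omega$ it coincides with the solution of Lemma 3. We now bound $w$ everywhere on its interval of existence.

STEP 2: The types (2.6) during stage $n$. Normalize these types as in (4.1), for all orientations. The types $R_h$ lie entirely in regions $\Omega$, so $U\lesssim1$ on them.

By Lemmas 1 and 2, every collision of the other types is one of those considered in Section 4, after a permutation of directions. The only stiff ones are collisions of $P_h$ with $R_h$. These take place inside a region $\Omega$, where (4.12) holds. The remaining terms have total weight $\mathcal O(\varepsilon)$. A continuity argument gives

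$$|U-U(t_n)|\lesssim\varepsilon\qquad\text{on the first two families in (2.6).}\tag{5.1}$$

STEP 3: The discarded packets. Let $\mathcal F$ be the family of triples whose smallest generation is $n-2$. By Lemma 1(ii), after time $t_{n+1}$ they collide only with one another.

Consider first stage $n+1$, in its rescaled variables. Let $G_0$ and $G_1$ consist of the permutations of $(n-2,n-1,n)$ and of $(n-2,n-1,n+1)$ respectively. Let $G_2$ contain the other types in $\mathcal F$. Call $S_q$ the supremum of $\ell_{n-1}w$ on $G_q$, from $t_{n+1}$ up to the current time. By (5.1), initially

$$S_0\lesssim\lambda^{-\alpha},\qquad S_1\lesssim1,\qquad S_2\lesssim\lambda^\alpha.\tag{5.2}$$

Lemma 1, applied to stage $n+1$, has three consequences.

- Two triples of $G_0\cup G_1$ which meet have the same type, and thus relative speed $\mathcal O(\eta)$.
- A type containing both $n-2$ and $n$ takes part only in collisions which preserve types. Those outside $G_0$ therefore remain zero.
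- The only other nonzero types which meet $G_0$ are permutations of $(n-2,n-1,n-1)$. Each of their characteristics does so for a time $\mathcal O(\lambda)$.

It follows that the increments of $S_0,S_1,S_2$ are bounded by absolute constants times

$$\int S_0(\eta S_0+S_2)\,d\tau,\qquad\int\big[\eta S_1^2+S_2(S_1+S_2)\big]\,d\tau,\qquad\lambda S_0S_2+\int S_2(S_1+S_2)\,d\tau .$$

Suppose that $S_0,S_1$ are at most twice the bounds in (5.2). Then $\lambda S_0\lesssim\varepsilon^2$, and Gronwall's lemma gives $S_2\lesssim\lambda^\alpha$. For small $\lambda,\eta$, this improves the assumed bounds on $S_0,S_1$. Hence (5.2) holds throughout the stage.

For $t\ge t_{n+2}$ we use the original variables. Triples of $\mathcal F$ which meet now have relative speed $\mathcal O(\sigma_n)$. By (2.5), $S\doteq\sup_{\mathcal F}w$ satisfies $\dot S\lesssim\sigma_nS^2$ in integral form. Moreover,

$$\sigma_n\,|t_{n+2}|\,S(t_{n+2})\lesssim\ell_n\,\frac{\lambda^{-\alpha}}{\ell_{n-1}}=\varepsilon^2 .$$

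Therefore $S(t)\le2S(t_{n+2})$ up to time zero.

From now on, $C$ may depend on all the parameters. Steps 2 and 3 show that

$$w\le\frac C{\ell_k}\qquad\text{on triples whose smallest generation is }k.\tag{5.3}$$

By Lemma 2, during stage $n$ only triples with $k\le n-1$ carry nonzero values. Thus $w$ is bounded on every stage, and exists for all $t\in[t_2,0[$.

STEP 4: Regularity of $f=\chi w$. The initial datum is nonnegative and compactly supported. It is a sum of smooth functions $\bar f_g$, one for each $g\ge2$. By (2.1) and the definition of $\chi$, since $\lambda<\mu\nu$,

$$\|\bar f_g\|_{L^\infty}+\lambda^g\|\nabla_{x,v}\bar f_g\|_{L^\infty}\le C\Big(\frac{\lambda^\alpha}{\mu\nu}\Big)^g,\qquad\text{so that}\qquad\|\bar f_g\|_{C^\beta}\le C\Big(\frac{\lambda^{\alpha-\beta}}{\mu\nu}\Big)^g.$$

Hence $\bar f\in C^\beta$.

Since $\chi$ is unbounded, we must check that $f$ is bounded before time zero. For $I\subseteq\{1,2,3\}$ and $L>0$, set

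$$H_I(t)\doteq\sup\ w(t)\prod_{i\in I}\min\{\chi_i,L\}.$$

At time $t_2$ these quantities are bounded uniformly in $L$, because $\lambda^\alpha<\mu\nu$. In the $i$-th gain term, one factor carries the $i$-th label of the given triple and the other carries the remaining two. By (2.5), in integral form,

$$\dot H_I\lesssim\sum_{i=1}^3H_{I\setminus\{i\}}\,H_{I\cap\{i\}}.$$

We know that $H_\emptyset$ is bounded on compact subintervals of $[t_2,0[$. Induction on $|I|$ and Gronwall's lemma give the same for every $H_I$, uniformly in $L$. Thus $f$ is a bounded solution of (1.1) on such intervals, with velocities in $[0,2]^3$. By uniqueness, it is the continuous solution of the Cauchy problem.

STEP 5: The density. During stage $n$, (2.5) and (5.3) give $\rho\le C\lambda^{-n}$.

For the opposite bound, take a mirror. Let $x$ be the position of one of its triples with $\omega_i=0$ and $s_i$ at the center of a bump of $\varphi_i$, for $i=1,2,3$. For small $\eta$, every triple of that type passing through $x$ has $\varphi_i(s_i)=1$ for all $i$. By (R1) and (5.1), $U\ge\frac12$ on these triples. Therefore

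$$\rho(t,x)\ge\frac D{2\ell_{n-2}}.$$

During stage $n$, $|t|$ is comparable with $(\lambda/\mu)^n$. This proves the first part of (1.3), with

$$p=\frac{\ln\lambda}{\ln(\lambda/\mu)}>1.$$

Finally, a triple with smallest generation $k\ge1$ carries a nonzero value only for $t\ge t_{k+1}$. By (2.1), its position then satisfies $|x|\le C\ell_k$. The same bound is obvious for $k=0$. Now (5.3) and (2.5) yield $\rho\le C/|x|$. $\square$

## 6 - Concluding remarks

If $f$ solves (1.1), so does $Lf(Lt,Lx,v)$. Taking $L$ large, we see that blow-up occurs for data of arbitrarily small mass and energy. Rescaling $x_i$ and $v_i$ separately in each direction extends the theorem to parallel rectangular boxes. The exponent $p$ can be taken arbitrarily close to $1$.

The third dimension enters through (1.4). A sheet has two tangential directions, which are compressed at alternate stages, each by the factor $\lambda^2$. In the plane there is only one such direction, and the corresponding range for $D$ is empty. This agrees with the bounds on line integrals found in [3]. Our construction therefore does not apply to the planar Broadwell model.

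Nor does it apply to spheres. It uses flat faces in two ways: collisions create no new labels, and the frequent collisions inside a mirror nearly cancel.

The restriction $\beta<1$ reflects the condition $D\lambda^2\ll1$. Each amplitude in the initial datum is tuned so that its sheet has the right density when it becomes a mirror, and we make no claim of stability. Whether (1.1) can blow up from $C^\infty$ data is not decided here.
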